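\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\e}{\epsilon}
\newcommand{\uc}{\underline c}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\title{Fisher-KPP equations with general and almost periodic spatial dependence. Bounded width of solutions in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We study whether solutions of a spatially heterogeneous Fisher-KPP equation on $\R^N$ pass from $0$ to $1$ across a zone of bounded width. For ignition reactions this is known to hold when $N\le3$ and to fail in general when $N\ge4$, while the KPP case has remained open in non-periodic media for $N\ge2$. We prove that, in every dimension and with no recurrence assumption, the width is bounded if the generalized principal eigenvalue is less than twice the least mean of the growth rate. The constant two is optimal. In almost periodic media we give a necessary and sufficient condition in terms of top Lyapunov exponents, again in every dimension.

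\section{Introduction}

This paper concerns the zone in which solutions of the Fisher-KPP equation
\begin{equation}\label{main}
u_t=\Delta u+u\,g(x,u),\quad t>0,\ x\in\R^N,\qquad u(0,\cdot)=u_0,
\end{equation}
pass from $0$ to $1$. Here $N\ge1$ is arbitrary, and $g$ and $u_0$ satisfy

\medskip
\noindent{\bf (H1)} $g$ is Lipschitz continuous on $\R^N\times[0,1]$ and nonincreasing in $u$; $g(\cdot,1)=0$; and $\inf_xg(x,u)>0$ for each $u\in[0,1)$.

\medskip
\noindent{\bf (H2)} $u_0$ is measurable, $0\le u_0\le1$, $u_0\not\equiv0$, and $\delta_0:=\inf_{x\in{\rm supp}\,u_0}\int_{B_1(x)}u_0>0$.

\medskip
\noindent We write $c(x)=g(x,0)$. Some results also require

\medskip
\noindent{\bf (H3)} $c$ is almost periodic in the sense of Bohr.

\medskip
The model case is $g=c(x)(1-u)$. Hypothesis (H2) covers all nontrivial compactly supported data with values in $[0,1]$, as well as characteristic functions of half-spaces and of arbitrary unions of unit balls. The solution converges to $1$ locally uniformly. The question is whether it does so through an interface of bounded width, or whether new colonies appear arbitrarily far ahead of the invaded region.

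For $N=1$ this question is tied to the existence of transition fronts \cite{BH,Na}, and much is known. Nolen, Roquejoffre, Ryzhik and Zlato\v s \cite{NRRZ} found that a strong localized heterogeneity destroys all transition fronts. Zlato\v s \cite{Z1} constructed fronts when the generalized principal eigenvalue is less than $2\inf c$. Unbounded widths occur in slowly varying media \cite{HN} and in random media \cite{CDS}, and the latter paper asks whether small oscillation of $c$ restores boundedness. For almost periodic media, Nadin and Rossi \cite{NR} gave a spectral condition for the existence of fronts. Recently Liang, Xu, Zhou and Zhou \cite{LXZZ} obtained an upper bound for their mean speed, together with results on unbounded widths.

For $N\ge2$, the notion of bounded width was introduced by Zlato\v s \cite{Z2}. He proved it for general ignition reactions when $N\le3$, and gave counterexamples when $N\ge4$. His extension to monostable reactions requires the growth rate at small $u$ to be below a quarter of the square of a lower bound for the spreading speed, which excludes KPP reactions. The multidimensional entire solutions in \cite{Z1} require a pointwise gradient bound on a generalized eigenfunction. Spreading sets are well studied \cite{BN}, but they locate the interface only up to $o(t)$. To our knowledge, no general bounded width theorem was available for \eqref{main} in non-periodic media with $N\ge2$, even for $c$ close to a constant.

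Our approach starts from an idea used by Onyido and Shen \cite{OS} for almost periodic nonlocal equations. When eigenfunctions are unavailable, they integrate the evolution in time against an exponential weight. This produces a positive test function, through which a Lyapunov exponent is identified with a generalized principal eigenvalue. We apply this device both to the linearization of \eqref{main} and to the nonlinear solution itself. It lets us compare the growth rate of the leading edge with the generalized principal eigenvalue, and this comparison decides the width.

Subsection 1.1 fixes the terminology, subsection 1.2 contains the theorems, and subsection 1.3 comments on them.

\subsection{Notations and definitions}

\begin{definition}[\cite{Z2}]\label{def-width}
A solution $u$ has {\rm bounded width} if for each $\eta\in(0,1/2)$ there are $L,t_0>0$ such that
\begin{equation}\label{width}
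u(t,x)\ge\eta\quad\Longrightarrow\quad\max_{|y-x|\le L}u(t,y)\ge1-\eta\qquad\text{for all }t\ge t_0,\ x\in\R^N.
\end{equation}
\end{definition}

For a bounded function $b$, let $\LL_b=\Delta+b$, and let $p^b_t(x,y)$ be the (symmetric) kernel of $e^{t\LL_b}$. We drop the index when $b=c$.

\begin{definition}
The {\rm generalized principal eigenvalue} of $\LL_b$ is
$$
\lambda_1(b)=\inf\{\lambda\,|\,\exists\,\phi>0,\ \LL_b\phi\le\lambda\phi\}
=\sup\Big\{\int b\chi^2-|\nabla\chi|^2\,\Big|\,\chi\in C_c^\infty,\ \int\chi^2=1\Big\}
$$
(see \cite{BR} for the equality). The {\rm top Lyapunov exponent} with weight $\xi\in\R^N$ is
$$
H_b(\xi)=\lim_{t\to\infty}\frac1t\ln\sup_x\int p^b_t(x,y)e^{\xi\cdot(y-x)}dy .
$$
\end{definition}

The limit exists by submultiplicativity. Put $\lambda_1=\lambda_1(c)$ and $H=H_c$. The {\it least mean} of $c$ is
$$
\uc=\sup_{R>0}\ \inf_{x\in\R^N}\frac1{|B_R|}\int_{B_R(x)}c\ \ge\ \inf c .
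$$
Under (H3) it is the mean value of $c$.

\subsection{Main results}

Hypotheses (H1) and (H2) are in force in all the statements. We begin with a lower bound on the growth rate of the leading edge, valid in every medium.

\begin{theorem}[Growth rate of the leading edge]\label{thm1}
For each $\gamma\in(0,2\uc)$ there are $K,\e>0$, depending only on $\gamma$, $g$ and $\delta_0$, such that
\begin{equation}\label{steep}
u(t+1,x)\ge e^\gamma u(t,x)-Ku(t,x)^{1+\e}\qquad\text{for all }t\ge2,\ x\in\R^N .
\end{equation}
\end{theorem}

Our next result deduces bounded width in general media.

\begin{theorem}[Bounded width in general media]\label{thm2}
If $\lambda_1<2\uc$, and in particular if $\sup c<2\inf c$, then $u$ has bounded width. The constants in \eqref{width} depend only on $\eta$, $g$ and $\delta_0$.
\end{theorem}

In almost periodic media the answer is complete. It involves the condition
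\begin{equation}\label{crit}
\text{for every $\xi$ with $H(\xi)=\lambda_1$, there is $\theta>1$ with $H(\theta\xi)<\theta\lambda_1$.}
\end{equation}

\begin{theorem}[Characterization in almost periodic media]\label{thm3}
Assume (H3).
\begin{itemize}
\item[(1)] If \eqref{crit} holds, then the conclusion of Theorem \ref{thm2} holds.
\item[(2)] If \eqref{crit} fails, then no solution with compactly supported $u_0$ has bounded width.
\end{itemize}
\end{theorem}

Finally, the second alternative does occur, and the constant $2$ in Theorem \ref{thm2} cannot be increased.

\begin{theorem}[Optimality]\label{thm4}
For every $N\ge1$ and $\e>0$, there is a Lipschitz almost periodic function $c$ on $\R^N$ with $1\le c\le2+\e$ for which \eqref{crit} fails.
\end{theorem}

\subsection{Remarks}

\begin{itemize}
\item[1.] The main content of the theorems is the case $N\ge2$. For $N=1$ they overlap with the works cited above. In contrast with the ignition case \cite{Z2}, there is no critical dimension.

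\item[2.] Under (H3), $H$ is convex and even with minimum $\lambda_1$. For a unit vector $e$, let $s(e)=\max\{s\ge0\,|\,H(se)=\lambda_1\}$. Then \eqref{crit} says that
$$
\inf_{s>0}H(se)/s<\lambda_1/s(e)\in(0,\infty]\qquad\text{for every }e .
$$
For $N=1$ this is the condition of \cite{NR}. It holds whenever $H$ has no flat part.

\item[3.] The uniformity in $u_0$ yields entire solutions. Take $u_0=1_{B_1(y_n)}$ with $|y_n|\to\infty$, and shift time so that $u(\cdot,0)$ first equals $1/2$ at $t=0$. In the situation of Theorem \ref{thm2} or Theorem \ref{thm3}(1), any limit satisfies \eqref{width} for all $t\in\R$. By Lemma \ref{hair} it connects $0$ at $t=-\infty$ to $1$ at $t=+\infty$. No gradient condition as in \cite{Z1} is needed.

\item[4.] Several tools are borrowed. Powers of eigenfunctions are the usual correctors for KPP equations \cite{Z1,NR}. Lemma \ref{mean} combines Davies' weighted $L^2$ method \cite{Da}, the geometric mean of two supersolutions \cite{DFP}, and a Jensen-type averaging argument in the spirit of \cite{OS}. Related inequalities for Green functions in ergodic potentials appear in \cite{Ru}. Lemma \ref{entropy} is modelled on Hamilton's gradient estimate \cite{Ha}. The function $H$ is the effective Hamiltonian of \cite{BN}.

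\item[5.] Without (H3), the condition $\lambda_1<2\uc$ is only sufficient, and we do not settle the case of equality. Also, Definition \ref{def-width} allows the invaded region to enclose pockets. We do not claim the existence of transition fronts in the more restrictive sense of \cite{BH}.
\end{itemize}

Section 2 gathers linear estimates and growth lemmas. Theorems \ref{thm1}--\ref{thm4} are proved in sections 3--6, respectively.

\section{Preliminary}

Below, $C$ and $\kappa$ are positive constants that may change from line to line. Let $M=\sup c$, and let $\Omega(c)$ be the set of locally uniform limits of translates of $c$. A {\it limit equation} is \eqref{main} with $g$ replaced by a locally uniform limit of its translates in $x$. It satisfies (H1) with the same bounds, and its linearization is $\LL_b$ for some $b\in\Omega(c)$. Note that $0<\lambda_1(b)\le\lambda_1$.

Let $k_t$ be the heat kernel, and let $\Gamma$ be the fundamental solution of $w_t=\Delta w+V(t,x)w$, where $0\le V\le M$. By the Feynman-Kac formula,
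\begin{equation}\label{gauss}
k_{t-s}(x-y)\le\Gamma(t,x;s,y)\le e^{M(t-s)}k_{t-s}(x-y),
\end{equation}
and pointwise convergence of such potentials implies pointwise convergence of the kernels. Comparing Gaussians in \eqref{gauss} gives the Harnack inequality
\begin{equation}\label{har}
w(s,y)\le e^M(1+t-s)^{N/2}e^{|x-y|^2/4(t-s)}\,w(t,x),\qquad s<t,
\end{equation}
for nonnegative solutions on $[s-1,t]$. It also shows that for each $B$ there is $A$ with
\begin{equation}\label{tail}
\int_{|y-x|\ge At}p^b_t(x,y)e^{B|y-x|}dy\le1\qquad\text{for }t\ge1,\ b\in\Omega(c).
\end{equation}
Suppose $z$ is bounded and $z_t-\Delta z-Vz\le F$ on $\{z>0\}$, where $F\ge0$ is bounded. Then the maximum principle gives
\begin{equation}\label{kato}
z_+(t,x)\le\int\Gamma(t,x;s,y)z_+(s,y)dy+\int_s^t\!\!\int\Gamma(t,x;r,y)F(r,y)\,dy\,dr .
\end{equation}
Finally, the elliptic Harnack inequality and interior estimates give
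\begin{equation}\label{grad}
|\nabla\ln\phi|\le C(N,B)\qquad\text{if $\phi>0$ and $|\Delta\phi|\le B\phi$ on $\R^N$.}
\end{equation}

In Lemmas \ref{hair} and \ref{ray}, $u$ is any $(0,1]$-valued solution on $[t-1,\infty)$ of \eqref{main} or of a limit equation. The constants do not depend on this choice.

\begin{lemma}\label{hair}
For $\delta,\eta\in(0,1)$ there is $t_*$ such that $u(t,x)\ge\delta$ implies $u(s,x)>1-\eta$ for all $s\ge t+t_*$.
\end{lemma}

\begin{proof}
By \eqref{har}, $u(t+1,\cdot)\ge\kappa\delta$ on $B_1(x)$. Compare $u$ with the solution of $v_t=\Delta v+v\inf_yg(y,v)$ with datum $\kappa\delta1_{B_1(x)}$. The latter tends to $1$ locally uniformly by the hair-trigger effect \cite{AW}.
\end{proof}

The first part of the next lemma is classical \cite{Si}. The second is the test function construction of \cite{OS}.

\begin{lemma}\label{test}
\begin{itemize}
\item[(1)] $H_b(0)=\lambda_1(b)$ for $b\in\Omega(c)$.
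\item[(2)] If $\gamma>H(\xi)$, there is $\phi$ with $\gamma^{-1}e^{\xi\cdot x}\le\phi\le C_\gamma e^{\xi\cdot x}$ and $0\le\gamma\phi-\LL\phi\le\gamma\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) We have $\|p_t^b(x,\cdot)\|_2\le Ce^{\lambda_1(b)t}$ for $t\ge1$. The Cauchy-Schwarz inequality on $B_{At}(x)$ and \eqref{tail} give $H_b(0)\le\lambda_1(b)$. Conversely, the $L^2$ norm of a symmetric kernel operator is at most its $L^\infty$ norm.

(2) Let $\phi(x)=\int_0^\infty e^{-\gamma t}\int p_t(x,y)e^{\xi\cdot y}dy\,dt$. Then $\gamma\phi-\LL\phi=e^{\xi\cdot x}$. The upper bound on $\phi$ follows from the definition of $H$, and the lower bound from $p_t\ge k_t$.
\end{proof}

Under (H3), each $b\in\Omega(c)$ is a uniform limit of translates of $c$, so $\lambda_1(b)=\lambda_1$.

\begin{lemma}\label{ldp}
Assume (H3). There is a convex even function $I:\R^N\to\R$ such that
$$
t^{-1}\ln p^b_t(x,x+tv)\to-I(v)\qquad\text{as }t\to\infty,
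$$
uniformly in $b\in\Omega(c)$, $x\in\R^N$ and bounded $v$. The functions $H$ and $I$ are convex conjugates, and $\min H=H(0)=-I(0)=\lambda_1$.
\end{lemma}

\begin{proof}
It suffices to treat $b=c$. Define $-I(v)=\limsup_{t\to\infty}\sup_xt^{-1}\ln p_t(x,x+tv)$, which is finite by \eqref{gauss}. Given $\e>0$, choose $\rho$ such that every ball of radius $\rho$ contains a point $z$ with $\|c(\cdot+z)-c\|_\infty\le\e$. Translation by such a $z$ changes $\ln p_s$ by at most $\e s$.

For arbitrarily large $s$ there is $x_0$ with $\ln p_s(x_0,x_0+sv)\ge-s(I(v)+\e)$. Translating, and using \eqref{har} in each variable, we get
$$
p_{s+2}(x,y)\ge\kappa e^{-s(I(v)+2\e)}\qquad\text{whenever }|y-x-(s+2)v|\le2,
$$
with $\kappa$ independent of $s$. The Chapman-Kolmogorov identity, restricted to a chain of unit balls, gives
$$
\liminf_{t\to\infty}\inf_x\frac1t\ln p_t(x,x+tv)\ge\frac{\ln(\kappa|B_1|)-s(I(v)+2\e)}{s+2}.
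$$
Letting $s\to\infty$ and then $\e\to0$ proves convergence, uniformly in $x$.

For bounded $v,v'$ with $|v-v'|\le\e$, \eqref{har} gives
$$
\ln p_t(x,x+tv)\le\ln p_{(1+\e)t}(x,x+(1+\e)tv')+C\e t+o(t).
$$
Hence $I$ is continuous and the convergence is locally uniform in $v$. Convexity follows from the Chapman-Kolmogorov identity, and evenness from the symmetry of $p_t$. Laplace's method and \eqref{tail} give $H(\xi)=\max_v(\xi\cdot v-I(v))$. The last assertion then follows from Lemma \ref{test}(1).
\end{proof}

\begin{lemma}\label{ray}
Assume (H3) and $0\le\lambda<-I(v)$. There is $\kappa>0$ such that
$$
u(t+s,x+sv)\ge\kappa\min\{1,e^{\lambda s}u(t,x)\}\qquad\text{for all }s\ge0,\ x\in\R^N.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{ldp} there is $s_0$ with $\int_{B_1(x)}p^b_{s_0}(y,z)dz\ge2e^{\lambda s_0}$ for all $b$, $x$ and $y\in B_1(x+s_0v)$. The solution with datum $\delta1_{B_1(x)}$ is at most $\delta e^{Ms_0}$ on $[0,s_0]$. So if $\delta\le\delta_1$ with $\delta_1$ small, it is at least half the solution of the linearized equation on that interval. Thus $u(t',\cdot)\ge\delta$ on $B_1(x')$ implies
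$$
u(t'+s_0,\cdot)\ge e^{\lambda s_0}\min\{\delta,\delta_1\}\quad\text{on }B_1(x'+s_0v).
$$
Iterate this, and use \eqref{har} on the first and last time intervals.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We reduce the theorem to a bound on Lyapunov exponents in spaces weighted by powers of positive eigenfunctions.

\begin{definition}\label{adm}
A number $\gamma>0$ is {\rm admissible} if there are $\theta>1$ and $\sigma,C_1>0$ with the following property. Whenever $b\in\Omega(c)$, $\gamma_0\le\gamma$, $\phi>0$ and $\LL_b\phi=\gamma_0\phi$,
$$
\int p^b_t(0,y)\phi(y)^\theta dy\le C_1e^{(\theta\gamma_0-\sigma)t}\phi(0)^\theta\qquad\text{for all }t\ge1 .
$$
\end{definition}

For such $\phi$ we have $\gamma_0\ge\lambda_1(b)>0$. So \eqref{grad} holds with a uniform constant, and $e^{t\LL_b}\phi=e^{\gamma_0t}\phi$.

\begin{lemma}\label{mean}
Every $\gamma\in(0,2\uc)$ is admissible.
\end{lemma}

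\begin{proof}
Choose $\theta>1$ and then $\e\in(0,1)$ such that
$$
2\sigma:=(\theta-1)\big((\theta+1)\uc-\theta\gamma\big)-\theta^2\e>0 .
$$
Let $b,\gamma_0,\phi$ be as in Definition \ref{adm}, with $\phi(0)=1$. No constant below depends on them. We build two weights comparable to $\ln\phi$ and combine them.

\step1 Convolving the normalized indicator of a ball with a wide mollifier, we get a probability density $\rho\in C_c^\infty$ with $\rho*c\ge\uc-\e/2$ and with $\|\nabla\rho\|_1$ as small as we wish. Put $\psi_1=\rho*\ln\phi$. By \eqref{grad}, $|\psi_1-\ln\phi|\le C$. Since $|\nabla\ln\phi|^2=\gamma_0-b-\Delta\ln\phi$, Jensen's inequality and \eqref{grad} give
\begin{equation}\label{psi1}
|\nabla\psi_1|^2\le\gamma_0-\rho*b+C\|\nabla\rho\|_1\le\gamma_0-\uc+\e .
\end{equation}

\step2 Let $w(t)=e^{t\LL_b}1_{B_1}$, so that $w(t)\le Ce^{\gamma_0t}\phi$, and put
$$
\phi^*=\int_0^\infty e^{-(\gamma_0+\e)t}w(t)\,dt .
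$$
Then $\LL_b\phi^*=(\gamma_0+\e)\phi^*-1_{B_1}$, and $\phi^*\ge\kappa$ on $B_1$ by \eqref{gauss}. Hence \eqref{grad} applies to $\phi^*$. By symmetry of the kernel, $\int\phi\phi^*=\e^{-1}\int_{B_1}\phi\le C$, and so $\phi\phi^*\le C$ pointwise. Therefore $\psi_0=\frac12\ln(\phi/\phi^*)$ is Lipschitz, $\psi_0\ge\ln\phi-C$ on $\R^N$, and $\psi_0\le C$ on $B_1$.

The function $\zeta=\sqrt{\phi\phi^*}$ satisfies
$$
\frac{\Delta\zeta}{\zeta}=\frac12\Big(\frac{\Delta\phi}{\phi}+\frac{\Delta\phi^*}{\phi^*}\Big)-|\nabla\psi_0|^2\le\gamma_0+\e-b-|\nabla\psi_0|^2 .
$$
Multiplying by $\chi^2$ and integrating by parts, we obtain
\begin{equation}\label{psi0}
\int(b+|\nabla\psi_0|^2)\chi^2-|\nabla\chi|^2\le(\gamma_0+\e)\int\chi^2\qquad\text{for }\chi\in H^1(\R^N).
\end{equation}

\step3 Put $\psi=\theta^{-1}\psi_0+(\theta-\theta^{-1})\psi_1$. Then $\psi\ge\theta\ln\phi-C$ on $\R^N$ and $\psi\le C$ on $B_1$. By the Cauchy-Schwarz inequality,
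$$
|\nabla\psi|^2\le|\nabla\psi_0|^2+(\theta^2-1)|\nabla\psi_1|^2 .
$$
For $\chi=e^\psi w$, \eqref{psi1} and \eqref{psi0} now give
$$
\frac12\frac d{dt}\int\chi^2=\int(b+|\nabla\psi|^2)\chi^2-|\nabla\chi|^2\le\Lambda\int\chi^2,
$$
where $\Lambda=\gamma_0+\e+(\theta^2-1)(\gamma_0-\uc+\e)$ satisfies $0\le\Lambda\le\theta\gamma_0-2\sigma$. Thus $\|\phi^\theta w(t)\|_2\le Ce^{\Lambda t}$. Using \eqref{har} and symmetry, and then the Cauchy-Schwarz inequality and \eqref{tail}, we get for $t\ge1$
$$
(e^{t\LL_b}\phi^\theta)(0)\le C\int_{B_1}e^{(t+1)\LL_b}\phi^\theta=C\int\phi^\theta w(t+1)\le Ct^{N/2}e^{\Lambda t}\le Ce^{(\theta\gamma_0-\sigma)t}.\qedhere
$$
\end{proof}

\begin{lemma}\label{prop}
If $\gamma$ is admissible, then \eqref{steep} holds with $K,\e$ depending only on $\gamma$, $g$ and $\delta_0$.
\end{lemma}

\begin{proof}
Put $m=e^\gamma$ and $C_0=2^{N/2}e^M$. Fix $\tau\ge2$ such that
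\begin{equation}\label{tau}
C_1(C_0m)^{2\theta}e^{-\sigma\tau}<1,
\end{equation}
and let $a=1/(2\tau)$.

\smallskip
\noindent{\it Claim.} There are $\e,K_0>0$ with the following property. For every $K\ge K_0$, every solution and every $t\ge\tau+2$, if the inequality in \eqref{steep} holds on $\R^N$ at time $t-\tau$, then it holds on $\R^N$ at time $t$.

\smallskip
Suppose not. After translations in $(t,x)$, we find $\e_n=a/(2n)$, $K_n\ge n^2+2m$, and solutions $u_n$ on $[-\tau-2,\infty)$ with nonlinearities $g_n=g(\cdot+x_n,\cdot)$. The inequality with constants $K_n,\e_n$ holds at time $-\tau$ and fails at $(0,0)$. Set
$$
d_n=u_n(0,0),\quad w_n=u_n/d_n,\quad\beta_n=K_nd_n^{\e_n},\quad W_n=w_n(-\tau,\cdot),\quad W_n^1=w_n(1-\tau,\cdot).
$$
These two facts read
\begin{equation}\label{two}
W_n^1\ge mW_n-\beta_nW_n^{1+\e_n},\qquad w_n(1,0)<m-\beta_n .
\end{equation}
In particular $\beta_n<m$, so $d_n<2^{-1/\e_n}\to0$.

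\step1 {\it Compactness.} By \eqref{har} and \eqref{two}, $w_n(s,y)\le Ce^{|y|^2/4(1-s)}$ for $-\tau-1\le s<1$. Let $\Gamma_n$ be the kernel with potential $g_n(x,u_n)$. For $|s|\le\tau$ we have $(1+a)|s|/(1+|s|)\le(\tau+\frac12)/(\tau+1)<1$. Hence \eqref{gauss} gives
\begin{equation}\label{dom}
\Gamma_n(0,0;s,y)\big(1+w_n(s,y)^{1+a}\big)\le C|s|^{-N/2}e^{-\kappa|y|^2/|s|},\qquad-\tau\le s<0 .
\end{equation}
Along a subsequence, $\beta_n\to\beta$ and $g_n(\cdot,0)\to b\in\Omega(c)$. Also $w_n\to w$ locally uniformly on $(-\tau-1,1)\times\R^N$, where $w_t=\LL_bw$. Since $u_n\to0$ there, both $\Gamma_n(0,0;-\tau,y)$ and $\Gamma_n(1,0;1-\tau,y)$ converge to $P(y):=p^b_\tau(0,y)$.

Let $W$ and $W^1$ be the limits of $W_n$ and $W_n^1$. By \eqref{dom}, $\int PW=1$. So $W>0$ by the strong maximum principle, and $W^1>0$ by \eqref{har}.

\step2 {\it We show that $\int PW\ln W\ge0$.} Let $v_n=u_n(\cdot+1,\cdot)$ and $z=mu_n-v_n$. On $\{z>0\}$,
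$$
z_t-\Delta z-g_n(x,u_n)z=\big(g_n(x,u_n)-g_n(x,v_n)\big)v_n\le Cu_n^2\le Cu_n^{1+a}.
$$
Moreover $z_+(-\tau,\cdot)\le K_nu_n(-\tau,\cdot)^{1+\e_n}$ and $z(0,0)>K_nd_n^{1+\e_n}$. Apply \eqref{kato}, divide by $K_nd_n^{1+\e_n}$, and use \eqref{dom} and $d_n^{a-\e_n}\le1$. This gives
$$
1<\int\Gamma_n(0,0;-\tau,y)W_n^{1+\e_n}dy+\frac C{K_n}.
$$
Since $\int\Gamma_n(0,0;-\tau,y)W_n\,dy=1$, it follows that
$$
\int\Gamma_n(0,0;-\tau,y)\,W_n\frac{W_n^{\e_n}-1}{\e_n}\,dy>-\frac C{\e_nK_n}\to0 .
$$
We have $|W_n(W_n^{\e_n}-1)/\e_n|\le C(1+W_n^{1+a})$. So \eqref{dom} and dominated convergence prove the assertion.

\step3 {\it We show that $\int PW\ln W<0$.} Put $r=m-\beta$. By \eqref{two}, $W^1\ge rW$. By \eqref{two} and Fatou's lemma, $\int PW^1\le r=r\int PW$. Hence $W^1=rW$, and $r=e^{\gamma_0}$ for some $\gamma_0\le\gamma$. Therefore
$$
\phi=\int_0^1e^{-\gamma_0s}w(s-\tau,\cdot)\,ds
$$
is a positive solution of $\LL_b\phi=\gamma_0\phi$, and in particular $\gamma_0>0$.

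By \eqref{har}, $W/C_0\le w(s-\tau,\cdot)\le C_0W^1$ for $s\in[0,1]$. Hence $W/(C_0m)\le\phi\le C_0mW$, and $e^{\gamma_0\tau}\phi(0)=\int P\phi\le C_0m$. Admissibility and \eqref{tau} give
$$
\int PW^\theta\le(C_0m)^\theta C_1e^{(\theta\gamma_0-\sigma)\tau}\phi(0)^\theta<1 .
$$
Jensen's inequality for the probability density $PW$ yields $(\theta-1)\int PW\ln W\le\ln\int PW^\theta<0$. This contradicts Step 2 and proves the Claim.

\step4 It remains to obtain \eqref{steep} for $2\le t\le\tau+2$. Let $d={\rm dist}(x,{\rm supp}\,u_0)$. By \eqref{gauss},
$$
\frac{u(t+1,x)}{u(t,x)}\ge\frac{k_{t+1}*u_0(x)}{e^{Mt}\,k_t*u_0(x)}\ge\kappa e^{d^2/4t(t+1)} .
$$
This is at least $m$ if $d\ge d_0$, for some $d_0$. If $d\le d_0$, then $u(t,x)\ge\kappa\delta_0$ by (H2), so the right side of \eqref{steep} is negative for large $K$. The Claim extends \eqref{steep} to all $t\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
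Combine Lemmas \ref{mean} and \ref{prop}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

An isolated colony cannot grow faster than the top Lyapunov exponent allows. The next lemma sets this against \eqref{steep}.

\begin{lemma}\label{bw}
If some $\gamma>\lambda_1$ is admissible, then \eqref{width} holds with constants depending only on $\eta$, $g$ and $\delta_0$.
\end{lemma}

\begin{proof}
Otherwise there are solutions $u_n$ with a common lower bound for $\delta_0$, times $t_n\to\infty$, and points $x_n$ such that
$$
u_n(t_n,x_n)\ge\eta,\qquad u_n(t_n,\cdot)<1-\eta\ \text{ on }B_n(x_n).
$$
A subsequence of $u_n(t_n+\cdot,x_n+\cdot)$ converges to an entire solution $U>0$ of a limit equation, with linearization $\LL_b$. We have $U(0,\cdot)\le1-\eta$. By Lemma \ref{prop}, $U$ satisfies \eqref{steep} for all $t\in\R$.

Choose $\gamma'\in(\lambda_1,\gamma)$ and $\delta\in(0,1)$ with $e^\gamma-K\delta^\e\ge e^{\gamma'}$. By Lemma \ref{hair}, $U(t,\cdot)<\delta$ for all $t\le-t_*$. Then \eqref{steep} gives $U(-t_*-n,\cdot)\le e^{-\gamma'n}$, and so
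$$
U(-t_*,\cdot)\le e^{-\gamma'n}\|e^{n\LL_b}1\|_\infty .
$$
The right side tends to $0$ by Lemma \ref{test}(1), since $\lambda_1(b)\le\lambda_1<\gamma'$. This contradicts $U>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\gamma\in(\lambda_1,2\uc)$ and apply Lemmas \ref{mean} and \ref{bw}.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

Hypothesis (H3) holds throughout this section. Part (2) rests on two lemmas. The first bounds the growth rate from above at points where $u$ is not much smaller than a linear supersolution.

\begin{lemma}\label{entropy}
Let $\gamma\le\lambda_1+1$, and let $\phi$ be as in Lemma \ref{test}(2). Suppose that $u\le\Phi:=Ae^{\gamma t}\phi$ for $t\ge0$. For every $\e>0$ there is $C_\e$, independent of $\gamma$, $\phi$ and $A$, such that
$$
1-e^\gamma\frac{u(t-1,x)}{u(t,x)}\le\e+\frac{C_\e}t\ln\frac{\Phi(t,x)}{u(t,x)}\qquad\text{for }t\ge8,\ x\in\R^N .
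$$
\end{lemma}

\begin{proof}
Let $\Gamma$ be the kernel with potential $g(x,u)$. For $t\ge4$ define
$$
(\Pi F)(t,x)=\frac1{u(t,x)}\int\Gamma(t,x;t-2,y)\,(uF)(t-2,y)\,dy .
$$
This operator is positive and $\Pi1=1$. Put
$$
Z=\ln(u/\Phi)\le0,\qquad\tilde u=u(\cdot-1,\cdot),\qquad\vartheta=(1-e^\gamma\tilde u/u)_+ .
$$
The function $uZ$ grows at most linearly in $x$, so $\Pi^jZ$ is finite.

\step1 Let $z=u-e^\gamma\tilde u$. On $\{z>0\}$ we have $u>\tilde u$, so
$$
z_t-\Delta z-g(x,u)z=e^\gamma\tilde u\,\big(g(x,u)-g(x,\tilde u)\big)\le0 .
$$
By \eqref{kato}, $\vartheta\le\Pi\vartheta$.

\step2 We show that $\vartheta\le\e+C_\e(\Pi Z-Z)$. Fix $(t,x)$. For $j=0,1$, set
$$
\nu_j(dy)=\Gamma(t-j,x;t-2,y)\frac{\Phi(t-2,y)}{\Phi(t-j,x)}\,dy,\qquad\zeta(y)=e^{Z(t-2,y)-Z(t,x)} .
$$
Then $\int\zeta\,d\nu_0=1$ and $\int\zeta\,d\nu_1=e^\gamma\tilde u/u$. Also $\nu_1\le C\nu_0$ by \eqref{gauss}.

We have $\Phi_t-\Delta\Phi-g(x,u)\Phi=q\Phi$ with $0\le q\le\lambda_1+1+M$. So the total masses $|\nu_j|$ satisfy
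$$
1-|\nu_j|=\frac1{\Phi(t-j,x)}\int_{t-2}^{t-j}\!\!\int\Gamma(t-j,x;r,y)(q\Phi)(r,y)\,dy\,dr\ge0 .
$$
Let $h\in(0,1)$. For $j=1$, the times $r>t-1-h$ contribute at most $Ch$. For the other times, $\Gamma(t-1,x;r,y)\le C_h\Gamma(t,x;r,y)$ by \eqref{gauss}. Hence
$$
1-|\nu_1|\le Ch+C_h(1-|\nu_0|).
$$
On the other hand,
$$
E:=(\Pi Z-Z)(t,x)=\int\zeta\ln\zeta\,d\nu_0=\int(\zeta\ln\zeta-\zeta+1)\,d\nu_0+1-|\nu_0| ,
$$
and $\zeta\ln\zeta-\zeta+1\ge\frac12(1-\zeta)_+^2$. Therefore
$$
\vartheta\le1-|\nu_1|+\int(1-\zeta)_+d\nu_1\le Ch+C_hE+C\sqrt{2E}.
$$
Taking $h$ small and using Young's inequality proves the assertion.

\step3 Let $n=\lfloor t/2\rfloor-1\ge t/4$. By Steps 1 and 2,
$$
n\vartheta\le\sum_{j=0}^{n-1}\Pi^j\vartheta\le n\e+C_\e(\Pi^nZ-Z)\le n\e-C_\e Z .\qedhere
$$
\end{proof}

The second lemma shows that growth at rate at most $\lambda_1$ is incompatible with bounded width.

\begin{lemma}\label{rigid}
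Let $U$ be a $(0,1]$-valued entire solution of a limit equation, with $U(0,0)=1/2$ and
\begin{equation}\label{slow}
U(t,x)\le e^{\lambda_1}U(t-1,x)\qquad\text{on }\R\times\R^N .
\end{equation}
Then there is no $L$ such that, for all $t\in\R$ and $x\in\R^N$,
\begin{equation}\label{wU}
U(t,x)\ge\tfrac12e^{-\lambda_1}\quad\Longrightarrow\quad\max_{|y-x|\le L}U(t,y)\ge\tfrac12 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that \eqref{wU} holds. Let $g^*$ be the nonlinearity of the limit equation, and let $b=g^*(\cdot,0)$.

\step1 By Lemma \ref{hair} and \eqref{har}, $U(t,x)$ tends to $0$ as $t\to-\infty$ and to $1$ as $t\to+\infty$. Let $T(x)$ be the first time at which $U(\cdot,x)=1/2$.

Let $0<\lambda<\lambda_1$. Lemma \ref{ray} with $v=0$ and $s=-\lambda^{-1}\ln U(t,x)$ gives $U(t+s,x)\ge\kappa$. Then $T(x)\le t+s+t_*$ by Lemma \ref{hair}. This proves the first of the bounds
\begin{equation}\label{tails}
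U(t,x)\le C_\lambda e^{\lambda(t-T(x))}\quad(t\in\R),\qquad U(t,x)\ge\kappa e^{\lambda_1(t-T(x))}\quad(t\le T(x)).
\end{equation}
The second follows from \eqref{slow} and \eqref{har}.

By \eqref{slow}, we may apply \eqref{wU} at $(T(x)-1,x)$. Iterating, we find for each $x$ and each integer $j\ge1$ a point $y$ with
\begin{equation}\label{chain}
|y-x|\le jL,\qquad T(y)\le T(x)-j .
\end{equation}

\step2 For $0<\delta<\lambda_1/4$, let $\gamma=\lambda_1-\delta$ and
$$
V(x)=\int_{\R}e^{-\gamma t}U(t,x)\,dt .
$$
The integral converges locally uniformly by \eqref{tails} and \eqref{har}. It satisfies
$$
\LL_bV=(\gamma+q)V,\qquad qV=\int_\R e^{-\gamma t}\big(b-g^*(x,U)\big)U\,dt .
$$
From now on the constants are independent of $\delta$. Using \eqref{tails} with $\lambda=3\lambda_1/4$, and $U\le1$, we get
\begin{equation}\label{V}
0\le qV\le C\int_\R e^{-\gamma t}U^2dt\le Ce^{-\gamma T},\qquad V\ge\frac\kappa\delta e^{-\gamma T}.
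\end{equation}
Thus $q\le C\delta$, and $|\nabla\ln V|\le C$ by \eqref{grad}.

Since $\lambda_1(b)=\lambda_1$, there is $\chi\in C_c^\infty$ with $\int\chi^2=1$ and $\int b\chi^2-|\nabla\chi|^2\ge\lambda_1-\delta/2$. Put $\omega=\chi/V$. Integration by parts gives
$$
\int V^2|\nabla\omega|^2=\int|\nabla\chi|^2+\frac{\Delta V}V\chi^2\le-\frac\delta2+\int q\chi^2 .
$$
Let $G=\{q\ge\delta/4\}$. Since $q\le C\delta$, we deduce that for some $\kappa_1>0$,
\begin{equation}\label{G}
\int V^2|\nabla\omega|^2\le C\delta,\qquad\int_G\chi^2\ge\kappa_1 .
\end{equation}

\step3 Let $x\in G$, take $y$ from \eqref{chain}, and let $D=B_{jL+1}(x)$. By \eqref{V}, $V(x)\le C\delta^{-1}e^{-\gamma T(x)}$, and hence $V(y)\ge\kappa e^{\gamma j}V(x)$. Integrating along segments parallel to $y-x$ gives
$$
\int_{B_1(x)}\omega^2\le2\int_{B_1(y)}\omega^2+2(jL)^2\int_D|\nabla\omega|^2 .
$$
Multiply by $V(x)^2$ and use $|\nabla\ln V|\le C$ to obtain
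$$
\int_{B_1(x)}\chi^2\le Ce^{-2\gamma j}\int_D\chi^2+C_j\int_DV^2|\nabla\omega|^2 .
$$
Sum over $x$ in a maximal $1$-separated subset of $G$. The balls $B_1(x)$ cover $G$, and the balls $D$ overlap at most $Cj^N$ times. By \eqref{G},
$$
\kappa_1\le Cj^Ne^{-3\lambda_1j/2}+C_j\delta .
$$
Choosing $j$ large and then $\delta$ small gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(1)]
By Lemma \ref{bw}, it suffices to find an admissible $\gamma>\lambda_1$.

By convexity, the open sets $\{\xi\,|\,H(\theta\xi)<\theta H(\xi)\}$ increase as $\theta\downarrow1$. By \eqref{crit} they cover the set $\{H=\lambda_1\}$, which is compact since $H(\xi)\ge|\xi|^2$. So there are $\theta>1$, $\sigma>0$ and $\gamma>\lambda_1$ such that
\begin{equation}\label{gap}
H(\theta\xi)\le\theta\lambda_1-2\sigma\qquad\text{whenever }H(\xi)\le\gamma .
\end{equation}

Let $b,\gamma_0,\phi$ be as in Definition \ref{adm}, with $\phi(0)=1$. Then $\lambda_1\le\gamma_0\le\gamma$. From $\int p_t^b(0,y)\phi(y)dy=e^{\gamma_0t}$, Lemma \ref{ldp} and \eqref{grad}, we get
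\begin{equation}\label{phib}
\ln\phi(tv')\le t\big(\gamma+I(v')\big)+o(t),
\end{equation}
uniformly in $b$, $\phi$ and bounded $v'$.

Let $0<|v|\le A$, and let $\xi$ maximize $\xi\cdot v$ on $\{H\le\gamma\}$. Since $\gamma>\min H$, the Lagrange multiplier rule gives $H(\xi)=\gamma$ and $v=sv'$, with $s>0$ and $v'\in\partial H(\xi)$. Thus $\gamma+I(v')=\xi\cdot v'$. The vector $v'$ is bounded, and so is $s$ because $\xi\cdot v'\ge\gamma-\lambda_1$. Applying \eqref{phib} at time $st$ gives $\ln\phi(tv)\le t\,\xi\cdot v+o(t)$. Hence, by \eqref{gap},
$$
\ln\big(p_t^b(0,tv)\phi(tv)^\theta\big)\le t\big(\theta\xi\cdot v-I(v)\big)+o(t)\le tH(\theta\xi)+o(t)\le t(\theta\gamma_0-2\sigma)+o(t).
$$
Integrating over $|v|\le A$ and using \eqref{tail} shows that $\gamma$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(2)]
There is $\xi$ with $H(\xi)=\lambda_1$ and $H(\theta\xi)\ge\theta\lambda_1$ for all $\theta>1$. The derivative of $H$ at $\xi$ in the direction $\xi$ is then at least $\lambda_1$. So $\xi\cdot v'\ge\lambda_1$ for some $v'\in\partial H(\xi)$. The convex set $\partial H(\xi)$ also contains $0$. Hence it contains a vector $v$ with
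$$
\xi\cdot v=\lambda_1,\qquad I(v)=\xi\cdot v-H(\xi)=0 .
$$

Let $u_0$ be compactly supported, and let $\gamma\in(\lambda_1,\lambda_1+1]$. Take $\phi$ from Lemma \ref{test}(2) with weight $-\xi$. By comparison, $u\le\Phi=Ae^{\gamma t}\phi$ for some $A$.

For large $n$, let $t_n$ be the first time at which $u(\cdot,nv)=1/2$. The bound $u\le\Phi$ gives $\gamma t_n\ge\lambda_1n-C_\gamma$. For $s\in(0,1)$, convexity gives $I(sv)\le-(1-s)\lambda_1<0$. So $t_n\le n/s+C_s$ by Lemmas \ref{ray} and \ref{hair}. Since $\gamma$ and $s$ are arbitrary, $t_n/n\to1$.

Along a subsequence, $u(t_n+t,nv+x)$ converges to an entire solution $U>0$ of a limit equation, with $U(0,0)=1/2$. For fixed $(t,x)$,
$$
\frac1{t_n+t}\ln\frac{\Phi(t_n+t,nv+x)}{u(t_n+t,nv+x)}\to\gamma-\lambda_1 .
$$
Lemma \ref{entropy} therefore gives
$$
1-e^\gamma\frac{U(t-1,x)}{U(t,x)}\le\e+C_\e(\gamma-\lambda_1).
$$
Letting $\gamma\downarrow\lambda_1$ and then $\e\to0$, we obtain \eqref{slow}. If $u$ had bounded width, then \eqref{width} with $\eta=e^{-\lambda_1}/4$ would give \eqref{wU} in the limit. Lemma \ref{rigid} rules this out.
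\end{proof}

\section{Proof of Theorem \ref{thm4}}

If $c$ depends only on $x_1$, then $H(se_1)$ is the corresponding one-dimensional exponent. So we may take $N=1$. The example is built by adding wide and rare plateaus, whose effect on $H$ is controlled by the following lemma.

\begin{lemma}\label{pert}
Let $c$ be periodic, and let $\xi,\eta>0$ satisfy $H_c(\xi)>\lambda_1(c)+\eta$. There is $C$ such that
$$
0\le H_{c+\eta h}(\xi)-H_c(\xi)\le C\bar h
$$
for every continuous $h$ with $0\le h\le1$ that shares a period with $c$. Here $\bar h$ is the mean of $h$.
\end{lemma}

\begin{proof}
Let $b=c+sh$ with $0\le s\le\eta$, and let $\gamma=H_b(\xi)$. Then $\gamma$ is the periodic principal eigenvalue of $e^{\mp\xi x}\LL_be^{\pm\xi x}$, with positive periodic eigenfunctions $\varphi_\pm$. First order perturbation theory gives
$$
\partial_s\gamma=\int h\varphi_+\varphi_-\Big/\int\varphi_+\varphi_- ,
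$$
with integrals over a period.

The functions $e^{\pm\xi x}\varphi_\pm$ solve $\LL_b\phi=\gamma\phi$ and decay at $\mp\infty$. So $\varphi_+\varphi_-$ is a constant multiple of the diagonal Green function
$$
G(x,x)=\sup\Big\{\chi(x)^2\,\Big|\,\int_\R\chi'^2+(\gamma-b)\chi^2\le1\Big\}.
$$
Now $\gamma$ is bounded, and $\gamma-\lambda_1(b)\ge H_c(\xi)-\lambda_1(c)-\eta>0$. Hence this quadratic form is equivalent to the square of the $H^1$ norm, uniformly in $h$ and $s$. Thus $\kappa\le G(x,x)\le C$, and $0\le\partial_s\gamma\le C\bar h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $\eta_0=1$ and $\eta_k=2^{-k}\e$ for $k\ge1$. We construct periodic functions
$$
c_0=1,\qquad c_{k+1}=c_k+\eta_kh_k,\qquad0\le h_k\le1,\quad|h_k'|\le1 .
$$
Writing $H_k=H_{c_k}$ and $\mu_k=\lambda_1(c_k)$, we require that
\begin{equation}\label{ind}
H_k(\xi)/\xi\ \text{ is strictly increasing on }\ \{\xi>0\,|\,H_k(\xi)\ge\mu_k+\eta_k\}.
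\end{equation}
This holds for $k=0$, since $H_0(\xi)=1+\xi^2$.

Assume \eqref{ind}. Choose $0<\xi<\xi'$ with
$$
H_k(\xi)=\mu_k+\eta_k+\eta_{k+1}/4,\qquad H_k(\xi')=\mu_k+\eta_k+\eta_{k+1}/3 .
$$
Let $h_k(x)=\cos^{2n}(\pi x/\ell)$, where $\ell$ is a multiple of a period of $c_k$. Its mean does not depend on $\ell$ and tends to $0$ as $n\to\infty$. By Lemma \ref{pert} and \eqref{ind}, we can fix $n$ so that, for all such $\ell$,
$$
H_{k+1}(\xi)/\xi<H_{k+1}(\xi')/\xi',\qquad H_{k+1}(\xi')<\mu_k+\eta_k+\eta_{k+1}/2 .
$$
As $\ell\to\infty$, $h_k\to1$ locally uniformly, and so $\mu_{k+1}\to\mu_k+\eta_k$. Fix $\ell$ so large that $|h_k'|\le1$ and $H_{k+1}(\xi')<\mu_{k+1}+\eta_{k+1}$. Since $r\mapsto rH_{k+1}(1/r)$ is convex, $H_{k+1}(s)/s$ is strictly increasing for $s\ge\xi'$. This gives \eqref{ind} for $k+1$.

The uniform limit $c$ of the $c_k$ is Lipschitz and almost periodic, and $1\le c\le2+\e$. By comparison, $|H-H_k|\le\|c-c_k\|_\infty\to0$. So \eqref{ind} shows that $H(\xi)/\xi$ is nondecreasing on $(\xi_0,\infty)$, where $\xi_0=\max\{\xi\,|\,H(\xi)=\lambda_1\}$. This forces $\xi_0>0$ and $H(\theta\xi_0)\ge\theta\lambda_1$ for all $\theta>1$. Thus \eqref{crit} fails.
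\end{proof}

\end{document}
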